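\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\en}{\mathsf e}
\newcommand{\sD}{\mathsf D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Nonlinear Diffusion from Exclusion Processes with Unknown Invariant Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider exclusion processes in dimension $d\ge3$ whose exchange rates have finite range, are invariant under translations and under $x\mapsto-x$, and are close to one. The rates do not depend on the scaling parameter and are otherwise arbitrary. We assume no reversibility, gradient condition or attractiveness, and nothing about the invariant measures. We prove that the hydrodynamic limit is a nonlinear diffusion equation $\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho)$, and that local equilibrium sets in at an algebraic rate from every initial configuration. The proof is an induction on scales. It rests on a pathwise representation of the derivatives of the semigroup with respect to the initial density profile.
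\end{abstract}

\maketitle

\section{Introduction}

\subsection{Scientific context}
A lattice gas with one conserved quantity and no preferred direction is expected to obey Fick's law, so that its density evolves on large scales according to
\begin{equation}\label{pde}
\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho).
\end{equation}
The physical argument uses only conservation, locality and symmetry. The standard proofs use much more.

The entropy method \cite{GPV} and the relative entropy method \cite{Y} start from an explicit family of invariant measures. In their basic form they also require the current to be a discrete gradient, see \cite{KL}. Models therefore have to be designed. Gon\c calves, Nahum and Simon \cite{GNS} obtained $D(\rho)=m\rho^{m-1}$, $0<m\le2$, by superposing constrained dynamics that are all gradient and all preserve the Bernoulli measures. Nahum later reached larger exponents \cite{N1} and every positive continuous $D$ \cite{N2}.

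The non-gradient method of Varadhan \cite{V} and Quastel \cite{Q} removes the second requirement. It covers speed-change exclusion processes that are reversible for Bernoulli measures \cite{FUY} or for mixing Gibbs measures \cite{VY}, and it has been made quantitative by Funaki, Gu and Wang \cite{FGW}. The first requirement remains, and an arbitrarily small change of the rates destroys it. The resulting stationary states are expected to be qualitatively different: Garrido, Lebowitz, Maes and Spohn \cite{GLMS} found by perturbation theory that their correlations generically decay like a quadrupole potential. Hydrodynamic equations for such systems were derived formally by Eyink, Lebowitz and Spohn \cite{ELS}.

Two lines of rigorous work avoid explicit invariant measures. In the hyperbolic scaling, attractiveness can take their place \cite{BGRS}. In the diffusive scaling, Bricmont and Kupiainen \cite{BK2} proved by renormalization that a small localized amount of energy diffuses in conservative coupled map lattices. That is the work closest in spirit to ours. It concerns continuous variables and a linear limit equation.

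\subsection{The class of models}
We treat \emph{every} inversion-symmetric, finite-range speed change of the symmetric simple exclusion process that is small enough, in each dimension $d\ge3$. The smallness threshold does not depend on the size of the system. An example is Kawasaki dynamics for the Ising model in $\Z^3$ with a different high temperature for each lattice direction. Inversion symmetry serves to exclude a mean current, which would be visible on a shorter time scale.

\subsection{Main result and strategy}
Theorem \ref{th:main} gives the hydrodynamic limit \eqref{pde} for any measurable initial profile. Theorem \ref{th:le} gives local equilibrium at an algebraic rate, uniformly in the initial configuration. We prove three assertions together, scale by scale.
\begin{itemize}
\item[(D)] After a discrete gradient is subtracted, the expected current at time $t$ is $O(t^{-1.45})$, whatever the initial configuration.
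\item[(C)] At scale $L$ the density follows \eqref{pde}, except with probability $\exp(-L^{2.15})$.
\item[(S)] Near constant profiles, the semigroup is a smooth function of the initial profile, with very slowly growing derivatives.
\end{itemize}
Assertion (D) takes the place of Varadhan's decomposition of the current and leads to (C). Assertions (C) and (S) give (D) at the next scale by a Taylor expansion, whose second-order term vanishes by symmetry.

The main difficulty is (S). Without attractiveness, a discrepancy between two coupled copies branches at a positive rate. We represent the derivatives instead by a signed field carried by the holes of a single copy. In typical regions this field is damped by exchanges between neighbouring holes. In an atypical region of size $L$ it may grow by a factor $\exp(CL^2)$, and (C) shows that such regions are rare enough to compensate.

Several ideas are borrowed. The linearized dynamics is viewed as a walk in a dynamic random environment, as in \cite{BK2}. Symmetry controls the drift in an induction on scales, as in \cite{BK1,SZ}. A loss of derivatives is repaired by interpolation, as in Nash--Moser schemes. The random colouring of Section \ref{sec:energy} is akin to colour-coding \cite{AYZ}.

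\subsection{Extensions and future work}
Our proof does not cover $d=1,2$. We use $d\ge3$ to obtain an exponent larger than $2$ in (C), and to make the noise in the signed field summable over scales. The result is perturbative, so it does not contain the degenerate models of \cite{GNS}. No exponent has been optimized.

\subsection{Outline of the paper}
Section \ref{sec:model} states the results. Section \ref{sec:proof} sets up the induction, proves (D) and deduces the theorems. Section \ref{sec:rep} proves (C) and the replacement lemmas, and Section \ref{sec:energy} proves (S). The appendices contain two elementary lemmas and the facts about \eqref{pde} that we use.

\section{Microscopic models and Main Result}\label{sec:model}

Throughout, $d\ge3$, $|x|$ is the maximum norm, $B(x,r)$ is the closed ball and $B_r=B(0,r)$. Let $\T_N=(\Z/N\Z)^d$ and $\T_\infty=\Z^d$. A function on $\T_N$ is also regarded as a periodic function on $\Z^d$, and as a function on $\R^d$ that is constant on the unit cubes centred at lattice points. For $\eta\in\{0,1\}^{\T_N}$ put $\tau_x\eta=\eta(x+\cdot)$ and $\check\eta(x)=\eta(-x)$. For a nearest-neighbour bond $b$, let $\eta^b$ be $\eta$ with the values at the two ends of $b$ exchanged, and let $\nabla_bF(\eta)=F(\eta^b)-F(\eta)$.

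\begin{Def}[Admissible rates]
The rates $(\mathbf c_b)$ are admissible, with range $\mathfrak r$ and strength $\epsilon$, if $\mathbf c_b$ depends only on the sites within distance $\mathfrak r$ of $b$, and
\[
\mathbf c_{b+x}(\eta)=\mathbf c_b(\tau_x\eta),\qquad \mathbf c_{-b}(\check\eta)=\mathbf c_b(\eta),\qquad|\mathbf c_b-1|\le\epsilon .
\]
We denote by $\eta_t$ the process on $\T_N$ with generator $\cL=\sum_b\mathbf c_b\nabla_b$, and by $P_t=P_t^N$ its semigroup.
\end{Def}

A \emph{solution} of \eqref{pde} is a $[0,1]$-valued function, weakly continuous in time, such that $\partial_t\rho=\sum_{i,l}\partial_i\partial_l\int_0^\rho D_{il}$ in the sense of distributions. For our matrices $D$ it exists and is unique, see Appendix \ref{app:pde}.

\begin{Def}
Random configurations $\eta^N\in\{0,1\}^{\T_N}$ are associated with a measurable profile $\rho:\R^d/\Z^d\to[0,1]$ if $N^{-d}\sum_{x\in\T_N}G(x/N)\eta^N(x)\to\int G\rho$ in probability, for every continuous $G$.
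\end{Def}

\begin{Th}[Hydrodynamic limit]\label{th:main}
For every $d\ge3$ and every $\mathfrak r$ there is $\epsilon>0$ with the following property. For any admissible rates of range $\mathfrak r$ and strength $\epsilon$ there is a symmetric matrix function $D\in C^4([0,1])$, with $\frac12\le D\le2$, such that if $\eta_0$ is associated with a profile $\rho_0$, then for each $t>0$ the configuration $\eta_{N^2t}$ is associated with $\rho_t$, the solution of \eqref{pde} started from $\rho_0$.
\end{Th}

\begin{Th}[Local equilibrium]\label{th:le}
For the same rates there are $\delta_0>0$ and translation-invariant stationary measures $\mu_\alpha$ of the process on $\Z^d$, with density $\alpha\in[0,1]$, such that for every local function $F$
\[
\big|\E_\eta F(\tau_x\eta_t)-\mu_{\rho_t(x)}(F)\big|\le C_F\,t^{-\delta_0}.
\]
This holds for all $N\le\infty$, all $\eta$ and $x$, and $1\le t\le N^2$. Here $\rho$ is the solution of \eqref{pde} on $\R^d$ with $\rho_0=\eta$.
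\end{Th}

\section{Proof of Theorems \ref{th:main} and \ref{th:le}}\label{sec:proof}

\subsection{Scales and conventions}
Set
\[
a=2.9,\qquad A=100d,\qquad\sigma=1/2000,\qquad\beta=\sigma/5 .
\]
We choose positive numbers $\theta,\gamma,\delta,c,s,\kappa,1/K,1/p$ in this order, each small enough in terms of $d$ and the previous ones, with $K$ and $p$ integers. Next come large thresholds $L_*,R_*,r_0$, in this order, and finally $\epsilon\le r_0^{-a}$. Constants $C$, and those implied by $\lesssim$, depend only on $d$, $\mathfrak r$ and the exponents. They do not depend on $r_0,\epsilon,N$ or $\eta$. In an exponent, the constants in $O(s)$ and $O(c)$ depend only on $d$. A quantity is \emph{negligible in $r$} if it is $O(r^{-k})$ for every $k$. The size $N$ is finite until Subsection \ref{sub:end}.

Let $N_r$ and $M_r$ be the smallest odd integers above $r^{1+\kappa}$ and $r^{2+\kappa}$. Put
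\[
r_{n+1}=r_n^{1+c},\quad n(L)=\min\{n:r_n\ge L^{0.35}\},\quad \lambda_r^+=r^{-s(1-c/4)},\quad\lambda_r^-=r^{-s(1+c/2)}.
\]
Note that $\lambda^+_{r_{n+1}}\le\lambda^-_{r_n}$. For $N$ odd we identify $\T_N$ with the centred cube of side $N$. Then $P^N_tF$ is also a local function on $\Z^d$ and on any larger torus.

Fix a smooth even probability density $\psi$ supported in $B_1$, and write $\rho^\ell=\ell^{-d}\psi(\cdot/\ell)*\rho$. For a local function $F$, let $F^\ell$ be the same average of $x\mapsto F(\tau_x\eta)$, and let $\ip{F,\phi}=\sum_{x\in\Z^d}F(\tau_x\eta)\phi(x)$, with indices contracted. A \emph{Gaussian kernel} $q_u$ is the kernel of $\exp(u\nabla\cdot D\nabla)$ for a constant symmetric matrix $\frac12\le D\le2$. It acts on lattice functions by discrete convolution.

We identify a function $F$ of the configuration with its multilinear extension. For a profile $\rho:\T_N\to[0,1]$, the value $F(\rho)$ is then the mean of $F$ under the product measure with marginals $\rho$. We write $\partial_S$ for the derivative in the variables of a set $S$, $\mathrm d^kF$ for the $k$-th differential, $\|F\|$ for the supremum over configurations, and
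\[
[F]_\lambda=\max_{0\le k\le K}\lambda^k\sup_\eta\sum_{|S|=k}|\partial_SF(\eta)| .
\]

\begin{Def}[Flatness]
A profile $\rho$ is $r$-flat about $\alpha$ with constant $\Lambda$ if
\[
\Big|\sum_{x\in Q}(\rho(x)-\alpha)\Big|\le\Lambda\,\ell^{d-\delta}
\]
for all $\ell\in[(\log r)^{0.48},r^{s/\delta}]$ and all lattice rectangles $Q$ with at most $\ell$ sites per side. We say \emph{$r$-flat} if $\Lambda=1$, and \emph{weakly $r$-flat} if $\Lambda=\log\log r$. Flatness on a region refers to the rectangles inside it.
\end{Def}

Changing $\rho$ at two sites, or by at most $r^{-s}$ everywhere, adds at most $1$ to $\Lambda$. Restricting $\rho$ to a cube and viewing the cube as a torus multiplies $\Lambda$ by at most $2^d$. Bounds on sums over rectangles pass to smooth averages by summation by parts. For instance, $|\rho^\ell-\alpha|\lesssim\Lambda(\ell^{-\delta}+r^{-s})$ for all $\ell\ge(\log r)^{0.48}$.

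An \emph{envelope} is a function $\en(u)=(1+u/v)^{-\vartheta}+(1+u)^{-\vartheta'}$ with $v\ge1$, $0\le\vartheta\le\frac34$ and $0\le\vartheta'\le\frac15$. It is nonincreasing, $(1+u)^{3/4}\en(u)$ is nondecreasing, and $(1+u)^{-1/5}\le\en(u)\le2$.

\subsection{The inductive assertions}
Let $j_i=(\mathbf c_{\{0,e_i\}}-1)(\eta(0)-\eta(e_i))$, and let $J$ be the vector with components $\frac12(j_i+\tau_{-e_i}j_i)$. By symmetry $J$ is odd: $J(\check\eta)=-J(\eta)$. For a matrix-valued local function $h$, put $(\dv h)_i=\frac12\sum_l(\tau_{e_l}-\tau_{-e_l})h_{il}$. For smooth $\phi$, Taylor's formula gives
\begin{equation}\label{dyn}
\cL\ip{\eta,\phi}=\ip{\eta,\Delta\phi}+\ip{J+\dv h,\nabla\phi}+\ip{h,\nabla^2\phi}+\text{remainder}.
\end{equation}
The remainder pairs translates of $\eta(0)$, $j_i$ and $h$ with third derivatives of $\phi$ at nearby points.

We shall construct matrix functions $\Psi_m$ on $[0,1]$ such that
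\begin{equation}\label{psi}
\sup|\Psi_m^{(k)}|\le r_m^{1-a+2s}(\lambda^-_{r_m})^{-k},\qquad0\le k\le K .
\end{equation}
Given these, put
\[
h_m=\Psi_m(\eta^{r_m}(0)),\qquad H_n=\sum_{m<n}h_m,\qquad J_n=J+\dv H_n .
\]
Then $J_n$ is odd and $[J_n]_{\lambda^+_{r_n}}\lesssim1$. Moreover
\begin{equation}\label{hm}
[h_m]_{\lambda^-_{r_m}}\le r_m^{1-a+2s},\qquad\|\dv h_m\|+\sup_\eta\sum_x|\partial_x\dv h_m|\lesssim r_m^{-a+O(s)} .
\end{equation}
For $w\ge1$ define
\[
\widehat F_w(\alpha)=(P^{N_w}_{w^2}F)(\alpha),\qquad H_{[w]}=\sum_{m:\,r_{m+1}\le w}h_m,\qquad\Theta_w=(\widehat{H_{[w]}})_w ,
\]
where $\alpha$ stands for the constant profile. Thus $\Theta_w=0$ if $w<r_1$. The \emph{solution at scale $L$} means the solution of \eqref{pde} with $\rho_0=\eta_0$ and $D=I+\operatorname{sym}\Theta_w'$, where $w=L^\theta$.

\medskip
\noindent$(\mathrm D_n)$ The bound \eqref{psi} holds for $m<n$, and $\|P^N_{r_n^2}J_n\|\le r_n^{-a}$ for all $N\ge N_{r_n}$.

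\medskip
\noindent$(\mathrm C_L)$ For all $N\ge L$, $\eta$, $x$, $t\le L^2$ and $\ell\in[L^{1-\gamma},L]$, the solution $\rho$ at scale $L$ satisfies
\[
\PP_\eta\big(|\eta_t^\ell(x)-\rho_t^\ell(x)|>L^{-\gamma}\big)\le\exp(-L^{2.15}).
\]

\noindent$(\mathrm S_R)$ Let $R\le N\le R^3$ and $t\le R^2$, and let $\rho,\rho'$ be weakly $R$-flat on $\T_N$ about $\alpha\le\frac12$.
\begin{enumerate}
\item[(i)] If $k\le K$ and $|\phi_i|\le1-\rho$, then $|\mathrm d^kP_tF(\rho)[\phi_1,\dots,\phi_k]|\le R^{sk+\kappa}[F]_{\lambda_R^+}$.
\item[(ii)] If $F$ is supported in $B_{10R}$ and $|x|\ge N_R/4$ in $\T_N$, then $|\partial_xP_tF(\rho)|\le R^{-A}[F]_{\lambda^+_R}$.
\item[(iii)] Let $t\ge R$ and let $\en$ be an envelope. If $|q_u*(\rho-\rho')|\le\en(u)\log R$ for all Gaussian kernels with $1\le u\le2R^2$, then
\[
|P_tF(\rho)-P_tF(\rho')|\le R^s\en(t)\Lip(F)+R^{-A}\|F\| .
\]
Here $\Lip(F)$ is the supremum of $\sum_{x:\eta(x)=0}|\partial_xF(\eta)|$ over the configurations that are $R^{1/(1+c)}$-flat about $\alpha$.
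\end{enumerate}
For $\alpha>\frac12$, $(\mathrm S_R)$ asserts the same with particles and holes exchanged. The two cases are proved and used in the same way, and we write only the first.

\medskip
Assertion $(\mathrm D_0)$ holds because $\|J\|\le\epsilon$. We prove the following implications.
\begin{itemize}
\item For $L\ge L_*$, $(\mathrm C_L)$ follows from the assertions at scales up to $L^{1/2}$ (Proposition \ref{prop:C}).
\item For $R\ge R_*$, $(\mathrm S_R)$ follows from $(\mathrm C_L)$, $L\le R$, and the assertions at scales up to $R^{1/2}$ (Section \ref{sec:energy}).
\item $(\mathrm D_{n+1})$ follows from $(\mathrm C_L)$, $L\le r_{n+1}$, and the assertions at scales up to $r_n$ (Proposition \ref{prop:D}).
\end{itemize}
Here the scale of $(\mathrm D_n)$ is $r_n$. The first two implications invoke Lemmas \ref{lem:one} and \ref{lem:theta} at scales $w\le(2L)^\theta$, respectively $w\le(2R)^\theta$. Those lemmas rely only on scales up to $w^{225}$. Hence the three assertions hold at all scales above their thresholds.

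The assertions (D) are used through local correctors. Put $\Phi_0=0$ and, for $n\ge1$,
\[
\Phi_n=\int_0^{r_n^2}P_u^{M_{r_n}}J_n\,du .
\]
Let $G_n=J_n+\cL\Phi_n$ and $f_m=\Phi_{m+1}-\Phi_m$. By Lemma \ref{lem:speed}, $G_n=P^{M_{r_n}}_{r_n^2}J_n+O(e^{-r_n})$ for $n\ge1$. Also $\cL f_m=G_{m+1}-G_m-\dv h_m$. For $m\ge1$, up to an error $O(e^{-r_m})$,
\[
f_m=\int_{r_m^2}^{r_{m+1}^2}P_uJ_m\,du+\int_0^{r_{m+1}^2}P_u\dv h_m\,du
\]
on the torus of side $M_{r_{m+1}}$. For $m=0$ the first integral starts at $0$. Therefore, with $r=r_{m+1}$,
\begin{equation}\label{corr}
\|G_n\|\lesssim r_n^{-a},\qquad\|f_m\|\lesssim r^{2-a+4c},\qquad\|\cL f_m\|\lesssim r^{-a+4c}.
\end{equation}

\subsection{Decay of the corrected current}

\begin{Prop}\label{prop:D}
There is a choice of $\Psi_n$ for which $(\mathrm D_{n+1})$ holds.
\end{Prop}

\begin{proof}
Write $r=r_n$, $R=r_{n+1}$ and $U=P^{N_r}_{r^2}J_n$. The function $U$ is odd. By $(\mathrm D_n)$, $(\mathrm S_r)$(i) and Lemma \ref{lem:interp}, at every profile within $r^{-s}$ of a constant,
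\begin{equation}\label{dU}
|\mathrm d^kU[\phi_1,\dots,\phi_k]|\lesssim r^{-a}(\lambda_r^-)^{-k}\prod_i\sup|\phi_i|,\qquad k\le K .
\end{equation}
Define $\Psi_n$ by $\Psi_n(0)=0$ and $(\Psi_n')_{il}(\alpha)=-\mathrm dU_i(\alpha)[x\mapsto x_l]$. Then \eqref{dU} gives \eqref{psi}.

Fix $N\ge N_R$ and an initial configuration $\eta$. Let $\rho$ be the solution at scale $R$, and put $t=R^2$, $u=t-r^2$, $\alpha=\rho_u(0)$ and $\mathbf p=\nabla\rho_u(0)$. By Lemma \ref{lem:loc},
\begin{equation}\label{split}
P_tJ_{n+1}(\eta)=\E\,U(\eta_u)+\E\,\dv h_n(\eta_t)+O(r^{-A/2}).
\end{equation}
Apply Corollary \ref{cor:flat}(a), and Lemma \ref{lem:chain} with $\ell=\sqrt r$. Outside an event negligible in $r$, the configuration $\eta_u$ is $r$-flat about $\rho_t(0)$ on $B_{N_r}$, and at both times $u$ and $t$
\begin{equation}\label{rect}
\Big|\sum_Q(\eta-\rho)\Big|\lesssim l^d\big(\sqrt r/l+r^{-\delta/2}\big)
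\end{equation}
for all rectangles $Q\subset B_{N_r}$ with sides at most $l$.

\emph{Step 1: replacing $\eta_u$ by $\rho_u$.} For $n\ge1$ put $r'=r_{n-1}$. On $\T_{N_r}$,
\[
U=P_{r^2-r'^2}\big(P_{r'^2}J_{n-1}\big)+P_{r^2}\dv h_{n-1}.
\]
Both $P_{r'^2}J_{n-1}$ and $\dv h_{n-1}$ have $\Lip\lesssim r'^{-a+O(s)}\le r^{-a+3c}$. For the first, use $(\mathrm D_{n-1})$, $(\mathrm S_{r'})$(i) and Lemma \ref{lem:interp}. For the second, use \eqref{hm}. For $n=0$ we have $\Lip(J)\lesssim\epsilon$ instead. By \eqref{rect}, $(\mathrm S_r)$(iii) applies with $v=r$, $\vartheta=\frac12$ and $\vartheta'=\delta/4$. It gives
\[
|U(\eta_u)-U(\rho_u)|\lesssim r^{-a-\delta/3}.
\]

\emph{Step 2: Taylor expansion.} Split $\rho_u=\rho_{\rm e}+\rho_{\rm o}$ into its even and odd parts, and put $\varrho=N_r/R\lesssim r^{\kappa-c}$. By \eqref{reg}, on $B_{N_r}$ we have $\rho_{\rm e}=\alpha+O(\varrho^2)$ and $\rho_{\rm o}=\mathbf p\cdot x+O(\varrho^3)=O(\varrho)$. Since $U$ is odd, \eqref{dU} yields
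\[
U(\rho_u)=\tfrac12\big(U(\rho_{\rm e}+\rho_{\rm o})-U(\rho_{\rm e}-\rho_{\rm o})\big)=-\Psi_n'(\alpha)\mathbf p+O(r^{-a-3c+O(s)}).
\]

\emph{Step 3: the gradient term.} By \eqref{rect} and \eqref{reg},
\[
\eta_t^r(0)=\alpha+O(r^{-\delta/2}+r^2/R^2),\qquad\nabla\eta_t^r(0)=\mathbf p+O(r^{-1-\delta/2}+r^2/R^3).
\]
Together with \eqref{psi}, this gives $\dv h_n(\eta_t)=\Psi_n'(\alpha)\mathbf p+O(r^{-a-3c+O(s)})$.

The main terms cancel in \eqref{split}. What remains is $O(r^{-a-3c+O(s)})$. This is less than $R^{-a}=r^{-a-2.9c}$, because $s\ll c$ and $r\ge r_0$.
\end{proof}

\subsection{Characterization of the limit}\label{sub:end}
By Lemma \ref{lem:theta}, $\Theta_w$ converges in $C^5$ to some $\Theta$, at rate $w^{-\delta}$. Put $D=I+\operatorname{sym}\Theta'$. By Lemma \ref{lem:stab} and \eqref{reg}, at times of order $L^2$ the solution at scale $L$ differs from the solution with coefficient $D$ by at most a negative power of $L$.

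\begin{proof}[Proof of Theorem \ref{th:main}]
For $t\le1$, apply $(\mathrm C_N)$ with $\ell=N^{1-\gamma}$ and rescale diffusively. The rescaled initial data converge weakly to $\rho_0$, in probability. Solutions depend continuously on their data in the weak topology (Appendix \ref{app:pde}), so the claim follows. The Markov property extends it to all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:le}]
By Lemma \ref{lem:theta}, $\widehat F_w$ converges in $C^5$ at an algebraic rate. Its limit at $\alpha$ is a positive normalized linear functional of $F$, and so defines a probability measure $\mu_\alpha$. This measure is translation invariant with density $\alpha$.

Let $L=\sqrt t$, $w=L^\theta$ and $\ell=w^6$. By \eqref{point}, $\E_\eta F(\eta_t)$ is within $C_Fw^{-\beta}$ of $\E_\eta\widehat F_w(\eta^\ell_{t-w^2}(0))$. Lemma \ref{lem:chain} and \eqref{reg} replace the argument of $\widehat F_w$ by $\rho_t(0)$, with an algebraic error. This proves the estimate for finite $N$. The case $N=\infty$ follows by periodizing $\eta$ and letting $N\to\infty$. Finally, the estimate and Lemma \ref{lem:max} show that the process started from the Bernoulli measure of density $\alpha$ converges in law to $\mu_\alpha$. Hence $\mu_\alpha$ is stationary.
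\end{proof}

\section{Replacement Lemmas}\label{sec:rep}

\subsection{Concentration}
A \emph{test function at scale $\ell$} is a smooth function $\phi$ on $I\times\R^d$, where $I$ is a time interval of length $O(\ell^2)$, which is supported in a ball of radius $O(\ell)$ and satisfies $|\partial_t^i\nabla^k\phi|\lesssim\ell^{-d-2i-k}$ for $i\le1$, $k\le3$. Its \emph{cell} is the product of $I$ with the $\ell$-neighbourhood of that ball. Put
\[
Z(\phi)=\Big[\ip{\eta_t,\phi_t}\Big]_{t=\inf I}^{t=\sup I}-\int_I\Big(\ip{\eta_t,(\partial_t+\Delta)\phi_t}+\ip{H_{n(\ell)}(\eta_t),\nabla^2\phi_t}\Big)dt .
\]
Deterministically, $Z(\phi)=O(1)$.

\begin{Lemma}\label{lem:conc}
Let $\ell\lesssim N$ be large. Let $\phi_1,\dots,\phi_\cN$ be test functions at scale $\ell$ whose cells have bounded overlap in $\R\times\T_N$. Then, for every $\eta$,
\[
\E_\eta\exp\Big(\ell^{2.18}\sum_i|Z(\phi_i)|\Big)\le\exp(\ell^{2.17}\cN).
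\]
\end{Lemma}

\begin{proof}
At the price of a factor $2^\cN$, we may replace $\sum|Z(\phi_i)|$ by $\sum\pm Z(\phi_i)$ with fixed signs. Let $\phi=\sum\pm\phi_i$ and $n=n(\ell)$. Write $\mathsf M^F$ for the Dynkin martingale of a local function $F$. By \eqref{dyn}, \eqref{corr} and $J_n=G_n-\cL\Phi_n$,
\[
\sum\pm Z(\phi_i)=\mathsf M+\sum_{m<n}\sum_x\int\nabla\phi_t(x)\cdot d\mathsf M_t^{\tau_xf_m}+O(\cN\ell^{-0.015}).
\]
Here $\mathsf M$ is the martingale part of $\ip{\eta_t,\phi_t}$, and we used $r_n^{-a}\le\ell^{-1.015}$. There are $O(\log\ell)$ scalar martingales on the right. By H\"older's inequality, it suffices to bound the logarithmic moment generating function of each by $\cN\ell^{2.16}$ at the point $\xi=\ell^{2.19}$.

Let $\Gamma(Y)=\sum_b\mathbf c_b(\nabla_bY)^2$. If a time-dependent function $Y$ satisfies $|\nabla_bY|\le1$, then $\exp(\mathsf M^Y-\int\Gamma(Y)dt)$ is a supermartingale. For $\mathsf M$ this gives the bound $C\xi^2\ell^{-d}\cN$, which suffices.

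Now let $f$ be a component of $f_m$, and put $f_x=\tau_xf$ and $r=r_{m+1}\le\ell^{0.35(1+c)}$. Let $\chi$ be the corresponding component of $\nabla\phi$, periodized. Then $|\chi|\lesssim\ell^{-d-1}$ and $\sum_x\int\chi^2dt\lesssim\cN\ell^{-d}$. The total variation in time of $\chi^2$, summed over $x$, is $O(\cN\ell^{-d-2})$. Since $\Gamma(f)=\cL f^2-2f\cL f$, integration by parts in time and \eqref{corr} give
\[
\mathcal Q:=\sum_x\int\chi^2\,\Gamma(f_x)\,dt=-\sum_x\int\chi^2\,d\mathsf M^{f_x^2}+O(\mathcal B),\qquad\mathcal B=\cN\ell^{-d}r^{2-2a+8c}.
\]
One exchange affects at most $V=Cr^{2d+c}$ of the functions $f_x$. Take
\[
Y=\sum_x\big(\xi\chi f_x-4V\xi^2\chi^2f_x^2\big).
\]
We have $\xi V\ell^{-d-1}\|f\|\lesssim\ell^{0.875-0.3d+O(c)}$, which is small since $d\ge3$. Hence $|\nabla_bY|\le1$, and by Cauchy--Schwarz $\int\Gamma(Y)dt\le4V\xi^2\mathcal Q$. On the other hand,
\[
\mathsf M^Y=\xi\sum_x\int\chi\,d\mathsf M^{f_x}+4V\xi^2\mathcal Q+O(V\xi^2\mathcal B).
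\]
So the logarithmic moment generating function is $O(V\xi^2\mathcal B)=O(\cN\ell^{3.05-0.3d+O(c)})$, as required.
\end{proof}

In particular, let $\phi$ be a time-independent test function at scale $\ell$, or a Gaussian kernel $q_{\ell^2}$, which is a rapidly convergent sum of such functions. For $v\le\ell^2$, outside an event negligible in $\ell$,
\begin{equation}\label{short}
|\ip{\eta_{t+v}-\eta_t,\phi}|\lesssim v/\ell^2+\ell^{-0.01}.
\end{equation}

\subsection{Comparison with the equation}

\begin{Prop}\label{prop:C}
Assertion $(\mathrm C_L)$ holds for $L\ge L_*$.
\end{Prop}

\begin{proof}
Put $w=L^\theta$, $\ell_1=w^6$, $H=H_{[w]}$ and $v_t=\eta_t^{\ell_1}$. Let $\mathcal T$ be the operator of Appendix \ref{app:pde}, and define the field $Z$ by
\begin{equation}\label{duh}
v=e^{t\Delta}v_0+\mathcal T(H^{\ell_1})+Z .
\end{equation}
The value $Z(t,y)$ is obtained by testing the dynamics against the backward heat kernel issued from $(t,y)$ and mollified at scale $\ell_1$. Decompose this kernel by a dyadic partition of unity in the parabolic distance to $(t,y)$. The pieces $\phi_l^{t,y}$ are test functions at scales $l\in[\ell_1,L]$. The part at distance more than $L$ is a sum of test functions at scale $L$ with Gaussian coefficients, and is treated like them. By \eqref{hm}, $\|H_{n(l)}-H\|\lesssim w^{-1}$. Hence
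\[
Z(t,y)=\sum_lZ(\phi_l^{t,y})+O(w^{-1}\log L).
\]

Consider a cylinder $[0,L^2]\times B(y_0,L)$. The mean of $|Z(\phi_l^{t,y})|$ over it is an average, over the shifts of a grid, of means of $\cN\asymp(L/l)^{d+2}$ terms as in Lemma \ref{lem:conc}. By Jensen's and Markov's inequalities, this mean is $O(l^{-0.01})$ except with probability $\exp(-l^{2.17}\cN)\le\exp(-L^{2.16})$.

Next let $W=|H^{\ell_1}(0)-\Theta_w(\eta^{\ell_1}(0))|$, which vanishes if $w<r_1$. Otherwise let $r=w^{15}$. By Lemmas \ref{lem:one} and \ref{lem:speed},
\[
W\le2w^{-\beta}-\cL\int_0^{r^2}P_u^{M_r}W\,du .
\]
So the mean of $\tau_yW(\eta_t)$ over the cylinder is at most $3w^{-\beta}$ plus a martingale. That martingale has jumps $O(w^{C(d)}L^{-d-2})$ and total intensity $O(L^{d+2})$. As $\theta$ is small, it exceeds $w^{-\beta}$ with probability at most $\exp(-L^3)$.

Take a union bound over the scales $l$ and over the cylinders within distance $L(\log L)^2$ of $x$. Since $W$ and $Z(\phi_l^{t,y})$ are bounded, outside the exceptional event
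\[
\|Z\|_{L,x}+\|H^{\ell_1}-\Theta_w(v)\|_{L,x}\lesssim w^{-\beta/2}.
\]
Lemma \ref{lem:stab} now gives $\|v-\rho\|_{L,x}\lesssim w^{-\beta/2}$.

Finally, subtract from \eqref{duh} the Duhamel formula for $\rho$, average at scale $\ell$, and evaluate at $(t,x)$. The initial data, and the replacement of $v_t^\ell$ by $\eta_t^\ell$, contribute $O(\ell_1/\ell)$. The $\mathcal T$ term contributes $O((L/\ell)^{d+2}w^{-\beta/2})$. The term $Z$ now involves only scales $l\ge\ell$. By Lemma \ref{lem:conc} it is $O(\ell^{-0.01}+w^{-1}\log L)$, except with probability $\exp(-L^{2.16})$. Since $\gamma\ll\theta$, the total is less than $L^{-\gamma}$.
\end{proof}

The next lemma brings the comparison down to microscopic scales. It also records how long before time $t$ a deviation was created. We write $\cF_t$ for the filtration of the process.

\begin{Lemma}\label{lem:chain}
Let $N\ge L$, let $t\in[L^2/4,L^2]$, and let $\rho$ be the solution at scale $L$. Let $\ell\le\sqrt L$ be large. The event that
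\[
\Big|\sum_{y\in Q}(\eta_t(y)-\rho_t(x))\Big|>\tfrac14\ell^{d-\delta}\quad\text{for some rectangle }Q\subset B(x,2\ell)
\]
is contained in a union of events $E_\tau$, indexed by $\tau=t$ and $\tau=4^i\ell^2<t$, $i\ge0$, such that
\[
\PP(E_\tau\mid\cF_{t-\tau})\le\exp(-\tau^{1.05}).
\]
\end{Lemma}

\begin{proof}
Put $\alpha=\rho_t(x)$, $\tau_{-1}=0$ and $\tau_i=4^i\ell^2$. Choose $I$ with $\tau_I\asymp L^{2-\gamma}$. Let $R_i=\tau_i^{1/2+\gamma/10}$, let $\ell_i=\tau_i^{(1-\gamma)/2}$ for $i\le I$, and let $\ell_{I+1}=L^{1-\gamma}$. Define
\[
\varrho_i=\sup_{B(x,R_i)}\big|\eta^{\ell_i}_{t-\tau_{i-1}}-\alpha\big| .
\]
By $(\mathrm C_L)$ and \eqref{reg}, $\varrho_{I+1}\lesssim L^{-\gamma/4}$ outside an event $E_t$. For $i\le I$, apply $(\mathrm C_{\sqrt{\tau_i}})$ to the process restarted at time $t-\tau_i$, and Lemma \ref{lem:max} to the corresponding solution. Outside an event $E_{\tau_i}$ this gives
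\[
\varrho_i\le\varrho_{i+1}+C\tau_i^{-\gamma/(4d+16)} .
\]
The suprema cost only polynomial union bounds, so these events have the stated conditional probabilities. Summing over $i$, we get $\varrho_0\lesssim\ell^{-\gamma/(2d+8)}$. Replacing $\eta_t$ by $\eta_t^{\ell_0}$ in the sum over $Q$ costs $O(\ell^{d-\gamma})$. Since $\delta\ll\gamma$, the lemma follows.
\end{proof}

If $\ell\ge(\log r)^{0.48}$, then $\tau^{1.05}\ge(\log r)^{1.008}$, and the union of the $E_\tau$ is negligible in $r$.

\begin{Cor}\label{cor:flat}
Let $r$ and $R$ be large.
\begin{enumerate}
\item[(a)] Let $N\ge L\ge r^{1+c}$, $t=L^2$ and $u\in[t-r^2,t]$. Outside an event negligible in $r$, $\eta_u$ is $r$-flat about $\rho_t(0)$ on $B_{N_r}$.
\item[(b)] Let $\eta_0$ be $R$-flat about $\alpha$ with constant $\Lambda\ge1$, and let $t_*:=(\log R)^{0.99}\le t\le R^2$. Then the solution at scale $\sqrt t$ satisfies $|\rho_t-\alpha|\lesssim\Lambda(t^{-\delta/3}+R^{-s})$.
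\end{enumerate}
\end{Cor}

\begin{proof}
For (a), use Lemma \ref{lem:chain} and $|\rho_u(x)-\rho_t(0)|\lesssim r^{\kappa-c}\ll r^{-s}$. For (b), use Lemma \ref{lem:max} with $\ell=t^{0.49}\ge(\log R)^{0.48}$.
\end{proof}

\subsection{Two-blocks and one-block estimates}

\begin{Lemma}[Localization]\label{lem:loc}
In the setting of Corollary \ref{cor:flat}(a), if $F$ is supported in $B_{10r}$, then
\[
\E\big|(P^N_{r^2}F-P^{N_r}_{r^2}F)(\eta_{t-r^2})\big|\lesssim r^{-A/2}[F]_{\lambda_r^+}.
\]
\end{Lemma}

\begin{proof}
Apply Dynkin's formula to $P^{N_r}_{t-u}F(\eta_u)$ on $[t-r^2,t]$. The generators of the two tori differ on this function only through bonds near the boundary of the small cube. When $\eta_u$ is flat, each such bond contributes $O(r^{-A}[F]_{\lambda_r^+})$ by $(\mathrm S_r)$(ii). The remaining event is negligible.
\end{proof}

The exponents in the next two lemmas do not depend on $\gamma$ or $\delta$. This keeps the accuracy of $(\mathrm C_L)$ from deteriorating along the induction.

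\begin{Lemma}[Two blocks]\label{lem:two}
Let $r$ be large, $\ell=r^{1-\sigma}$, $N\ge r^2$ and $t\ge r^4$. Let $F=\eta^\ell(0)-\eta^{\ell'}(y)$, where $\ell\le\ell'\le2\ell$ and $|y|\le4\ell$. Then, for every $\eta$,
\[
\PP_\eta\big(|F(\eta_t)|>r^{-\sigma/2}\big)\lesssim r^{-A/5}.
\]
\end{Lemma}

\begin{proof}
First consider the process on $\T_{N_r}$, started from a configuration $\eta$ that is $r$-flat with constant $2^d$. We claim that $|F(\eta_{r^2})|\lesssim r^{s-\sigma}$ outside a negligible event. To see this, follow the martingale $\mathsf M_u=P_{r^2-u}F(\eta_u)$.

Its initial value is a bounded combination of differences $P_{r^2}F_0(\tau_x\eta)-P_{r^2}F_0(\eta)$, where $F_0=\eta(0)$ and $|x|\lesssim\ell$. Since $|q_u*(\tau_x\eta-\eta)|\lesssim\ell/\sqrt u$, assertion $(\mathrm S_r)$(iii) gives $|\mathsf M_0|\lesssim r^{s-\sigma}$.

Put $v'=r^{2-3\sigma}$, and cut $[0,r^2-v']$ into intervals of length $v\asymp r^{2-19\sigma}$. Call the configuration at the end of an interval \emph{good} if it is weakly flat and if its difference $\phi$ from the configuration at the start satisfies
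\[
|q_u*\phi|\lesssim v/u+u^{-0.005}\qquad\text{for all Gaussian kernels with }v\le u\le2r^2 .
\]
It is good outside a negligible event, by Lemma \ref{lem:chain}, Corollary \ref{cor:flat}(b), and \eqref{short} with a polynomial union bound. By $(\mathrm S_r)$(iii) with $\vartheta=\frac34$ and $\vartheta'=0.005$, any two good outcomes give values of $\mathsf M$ that differ by $O(r^{s-12\sigma})$. Thus, outside a negligible event, the $O(r^{19\sigma})$ increments of $\mathsf M$ are all $O(r^{s-12\sigma})$. Azuma's inequality, applied to the truncated and recentred increments, gives $|\mathsf M_{r^2-v'}-\mathsf M_0|\le r^{-2\sigma}$ outside a negligible event.

By \eqref{short}, both $F(\eta_{r^2})$ and $\mathsf M_{r^2-v'}$ are within $O(r^{-\sigma})$ of $F(\eta_{r^2-v'})$, outside a negligible event. This proves the claim.

On $\T_N$ we may take $t=r^4$, by the Markov property. Apply Corollary \ref{cor:flat}(a) and Lemma \ref{lem:loc} to the $k$-th power of $F$, where $k=A/(2\sigma)$ is an even integer. With the claim, this gives $\E|F(\eta_t)|^k\lesssim r^{-0.45A}$. Markov's inequality concludes.
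\end{proof}

\begin{Lemma}[One block]\label{lem:one}
Let $w\ge r_0$, $\ell=w^6$ and $N\ge w^{15}$. Let $F$ be supported in $B_{10w}$, with $[F]_{\lambda_w^+}\le1$. For every $\eta$, $u\ge w^{30}-w^2$ and $|x|\le2\ell$,
\begin{equation}\label{point}
\E_\eta\big|P_{w^2}F(\tau_x\eta_u)-\widehat F_w(\eta_u^\ell(0))\big|\le\tfrac12w^{-\beta}.
\end{equation}
Moreover $\big\|P_{w^{30}}\big|F^\ell(0)-\widehat F_w(\eta^\ell(0))\big|\,\big\|\le w^{-\beta}$.
\end{Lemma}

\begin{proof}
We may take $u=w^{30}-w^2$. Put $\alpha'=\eta_u^\ell(0)$. Apply Lemma \ref{lem:two} at dyadic scales between $\sqrt w$ and $\ell$. Except with probability $O(1/w)$, we get $|\eta_u^{\sqrt w}-\alpha'|\lesssim w^{-\sigma/4}$ on $B_{3\ell}$. By Corollary \ref{cor:flat}(a), we may also suppose that $\eta_u$ is $w$-flat on $B(x,N_w)$. The constant about which it is flat is then within $O(w^{-s})$ of $\alpha'$.

Lemma \ref{lem:loc} replaces $P_{w^2}$ by $P_{w^2}^{N_w}$. On the small torus, compare $\tau_x\eta_u$ with the constant profile $\alpha'$ by $(\mathrm S_w)$(iii), with $v=w$, $\vartheta=\frac12$ and $\vartheta'=\sigma/8$. As $\Lip(F)\le w^s$, the error is $O(w^{2s-\sigma/4})$. This proves \eqref{point}.

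By Lemma \ref{lem:speed}, the variance of $F^\ell(0)$ at time $u+w^2$, given $\cF_u$, is at most $Cw^2\ell^d(\ell^{-d}M_w^d)^2\lesssim w^{-1}$. During the same time $\eta^\ell(0)$ changes by $O(w^2/\ell)$ in $L^1$. Also $|\widehat F_w'|\lesssim w^{2s}$, by $(\mathrm S_w)$(i). Averaging \eqref{point} over $x$ gives the second statement.
\end{proof}

\begin{Lemma}\label{lem:theta}
For $F$ and $w$ as in Lemma \ref{lem:one} and $w'\ge w$, we have $\|\widehat F_{w'}-\widehat F_w\|_{C^5}\lesssim w^{-2\delta}$. Consequently, for all $1\le w\le w'$,
\[
\|\Theta_w\|_{C^5}\le1/r_0,\qquad\|\Theta_{w'}-\Theta_w\|_{C^5}\le w^{-\delta}.
\]
\end{Lemma}

\begin{proof}
First let $w^{15}\le w'\le w^{225}$. Start the process on $\T_{N_{w'}}$ from the Bernoulli measure of density $\alpha$. By translation invariance, $\widehat F_{w'}(\alpha)$ is the mean of $F^\ell(0)$ at time $w'^2$. At that time $\eta^\ell(0)=\alpha+O(\ell^{-\delta})$ outside a negligible event, by Hoeffding's inequality and Lemmas \ref{lem:max} and \ref{lem:chain}. Lemma \ref{lem:one} gives $|\widehat F_{w'}-\widehat F_w|\lesssim w^{-5\delta}$. By (S)(i), the $K$-th derivatives of both functions are $O(w^{225(sK+\kappa)})$. Interpolation gives the $C^5$ bound. For larger $w'$, iterate. For $w'<w^{15}$, compare both functions with $\widehat F_{w^{225}}$.

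Now apply this to a multiple of $h_m$, starting from the scale $r_{m+1}$. By \eqref{hm} and (S)(i), $\|(\widehat{h_m})_w\|_{C^5}\lesssim r_m^{-3/2}$ for all $w\ge r_{m+1}$. Summing over $m$ gives the first bound on $\Theta$. The second follows by also taking $F=H_{[w]}$.
\end{proof}

\section{Energy Estimate}\label{sec:energy}

This section proves $(\mathrm S_R)$. Fix $R\le N\le R^3$ and a profile $\rho$ that is weakly $R$-flat about $\alpha\le\frac12$. We use two large constants $\ell_0$ and $T$, the second an integer. They are chosen in this order, after $L_*$ and before $R_*$. We assume that $(\epsilon+1/R)T\le1$.

\subsection{A pathwise representation of derivatives}
Let $\mathcal A=\R[z_1,\dots,z_K]/(z_1^2,\dots,z_K^2)$. It has the basis $z_B=\prod_{i\in B}z_i$, and the $\ell^1$ norm $|\cdot|$ of the coefficients is submultiplicative. Let $\mathcal A_i$ be the span of the $z_B$ with $\min B=i$, and let $\mathfrak m=\bigoplus_i\mathcal A_i$. The product of two elements of the same $\mathcal A_i$ is zero. Multilinear functions can be evaluated at $\mathcal A$-valued profiles, and $\mathrm d^kF(\rho)[\phi_1,\dots,\phi_k]$ is the coefficient of $z_1\cdots z_k$ in $F(\rho+\sum z_i\phi_i)$.

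A \emph{field} on $\eta$ is a map $g:\T_N\to\mathfrak m$ that vanishes on the particles of $\eta$. Write $\mathbf c_b=1-3\epsilon+6\epsilon\,\mathbf a_b$, so that $\frac13\le\mathbf a_b\le\frac23$. Let $W_b$ be the set of sites within distance $\mathfrak r$ of $b$.

\begin{Lemma}\label{lem:update}
Let $g$ be a field on $\eta$ with $\varrho:=\max_{W_b}|g|\le1$. Let $\eta'=\eta^b$ with probability $\mathbf a_b(\eta)$, and $\eta'=\eta$ otherwise. There is a random field $g'$ on $\eta'$, equal to $g$ outside $W_b$, such that $\max_{W_b}|g'|\lesssim\varrho$ and, for every $F$,
\[
\E F(\eta'+g')=(F+\mathbf a_b\nabla_bF)(\eta+g).
\]
\end{Lemma}

\begin{proof}
By multilinearity we may assume that $F$ depends only on $W_b$. Expand the right-hand side in $g$ and use the discrete Leibniz rule. It takes the form
\[
\sum_S\varkappa^1_S\,\partial_SF(\eta^b)+\sum_S\varkappa^0_S\,\partial_SF(\eta),
\]
where $S$ runs over sets of holes of $\eta^b$ and of $\eta$ respectively. For $S\neq\emptyset$, the coefficients lie in $\mathfrak m^{|S|}$ and are $O(\varrho^{|S|})$. Moreover $\varkappa^1_\emptyset=\mathbf a_b(\eta)+e$ and $\varkappa^0_\emptyset=1-\mathbf a_b(\eta)-e$, with $e\in\mathfrak m$ and $|e|\lesssim\varrho$.

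The term $e\nabla_bF(\eta)$ vanishes unless $b=\{x,y\}$ with $\eta(x)=1$ and $\eta(y)=0$. In that case
\[
\nabla_bF(\eta)=\partial_yF(\eta)-\partial_xF(\eta^b),
\]
and both derivatives are taken at holes. So $e$ can be absorbed in the coefficients with $|S|=1$.

It remains to construct, for each of the two outcomes, a field whose moments $\E\prod_{x\in S}g'(x)$, $S\ne\emptyset$, equal $\varkappa_S$ divided by the probability of the outcome. Start from zero, and go through the sets $S$ in order of increasing size. The current defect at $S$ is a sum of monomials $\xi z_B$ with $|B|\ge|S|$ and $|\xi|\lesssim\varrho^{|S|}$. For each of them, partition $B$ into nonempty sets $B_x$, $x\in S$, and add $\varsigma_x|\xi|^{1/|S|}z_{B_x}$ to $g'(x)$. Here $(\varsigma_x)$ is a new sign vector, uniform among those whose product is $\operatorname{sign}\xi$. This adds $\xi z_B$ to the moment of $S$. It does not change the moment of any set that does not contain $S$.
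\end{proof}

To \emph{recolour} a hole $x$ means to give it a uniform colour $i\in\{1,\dots,K\}$, and to replace $g(x)$ by $K$ times its $\mathcal A_i$ component. This preserves the mean of $F(\eta+g)$.

Let $\chi_1,\dots,\chi_K$ be functions on $\T_N$ with $|\chi_i|\le R^{-s}$. Sample $\eta_0$ from the product measure with profile $\rho$. Put $\sum_iz_i\chi_i(x)$ on each hole $x$, and recolour all holes to obtain $g_0$. Let $(\eta_t,g_t)$ and the colours evolve through the following events.
\begin{enumerate}
\item[(E1)] Each bond rings at rate $2(1-3\epsilon)$, and a fair coin is tossed. If the ends of the bond are holes of the same colour, both values of $g$ are replaced by their mean, and the coin is ignored. Otherwise the contents of the two sites are exchanged if the coin shows heads.
\item[(E2)] Each bond $b$ rings at rate $6\epsilon$. We apply Lemma \ref{lem:update} and recolour the holes in $W_b$. If $\varrho>1$, we update $\eta$ in the same way and take $g'=0$ on $W_b$.
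\item[(E3)] At the times $T,2T,\dots$, all holes are recoloured, one after the other.
\end{enumerate}
The marginal $\eta_t$ is our Markov process, also for the enlarged filtration $\cF_t$. Put $\zeta=0$ if $\eta_0$ is not $R$-flat about $\alpha$ with constant $2\log\log R$. This has negligible probability, by Hoeffding's inequality. Otherwise let $\zeta$ be the first time that $\max|g|>\lambda_R^+$. Put $\bar g_t=g_t\mathbf 1_{t<\zeta}$.

On two holes of the same colour, $F(\eta+g)$ is jointly affine in the two values of $g$. So the averaging in (E1) has the same mean effect as an exchange with probability $\frac12$. Hence
\begin{equation}\label{mart}
F(\eta_t+g_t)-\int_0^t(\cL F)(\eta_u+g_u)\,du\quad\text{is a martingale up to time }\zeta,
\end{equation}
with initial mean $F(\rho+\sum_iz_i(1-\rho)\chi_i)$.

Let $\omega$ be a probability weight on $\T_N$ with $\omega(x)\le e^{|x-y|/R}\omega(y)$. Define
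\[
\nn Y=\Big(\sum_x\omega(x)\,\E|Y(x)|^p\Big)^{1/p},\qquad X(t)=\nn{\bar g_t}.
\]

\begin{Prop}[Energy estimate]\label{prop:energy}
Let $\en$ be an envelope. Suppose that $\nn{g_0}\le\mathsf B$, and that $\nn{q_u*\E g_0}\le\mathsf B\,\en(u)$ for all Gaussian kernels with $1\le u\le2R^2$. Then $X(t)\le R^\kappa\mathsf B\,\en(t)$ for $t\le R^2$.
\end{Prop}

\begin{proof}[Proof of $(\mathrm S_R)$]
First take $\omega$ uniform and $\en$ constant, so that $X(t)\lesssim R^{\kappa-s}$. An event can cause the stopping only if a nearby value of $|g|$ already exceeds $\lambda_R^+/C$. Hence
\[
\PP(0<\zeta\le R^2)\lesssim R^2N^d(R^{\kappa-s}/\lambda_R^+)^p\le R^{2+3d-psc/5}.
\]
Apply \eqref{mart} to $P_{t-u}F$. At time $\zeta$ use the trivial bound $CN^{dK}\|F\|$. Since $p\gg K$,
\begin{equation}\label{repr}
P_tF\Big(\rho+\sum_iz_i(1-\rho)\chi_i\Big)=\E F(\eta_t+\bar g_t)+O(R^{-4A}\|F\|).
\end{equation}

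(i) It suffices to note that $|F(\eta_t+\bar g_t)|\le(K+1)[F]_{\lambda_R^+}$.

(ii) The derivative does not depend on $\rho(x)$, so we set $\rho(x)=0$. The resulting increase of the flatness constant by $1$ is harmless. Take $\chi_1=R^{-s}\mathbf 1_{\{x\}}$, the other $\chi_i$ zero, and $\omega(y)\propto e^{-|y|/R}$. Then $\mathsf B\lesssim\exp(-R^\kappa/4p)$. So $\E\max_{B_{10R}}|\bar g_t|$ is negligible, and \eqref{repr} gives the claim.

(iii) Let $\rho^{(\xi)}=\rho+\xi(\rho'-\rho)$ and $\underline\xi=\min(\xi,1-\xi)$. Then $|\rho'-\rho|\le(1-\rho^{(\xi)})/\underline\xi$. We integrate the derivative of $P_tF(\rho^{(\xi)})$ over $\xi\in[0,1]$. The range $\underline\xi<R^{1-2A}$ contributes at most $CN^dR^{1-2A}\|F\|$. In the remaining range, use the base profile $\rho^{(\xi)}$ with
\[
\chi_1=R^{-2A}(\rho'-\rho)/(1-\rho^{(\xi)}),\qquad 0/0=0,
\]
the other $\chi_i$ zero, and $\omega$ uniform. We can take $\mathsf B\lesssim R^{-2A}\underline\xi^{\,1/p-1}\log R$, which is integrable in $\xi$. By Lemma \ref{lem:chain} and Corollary \ref{cor:flat}(b), $\eta_t$ is $R^{1/(1+c)}$-flat about $\alpha$ outside a negligible event. When it is flat, $|F(\eta_t+\bar g_t)-F(\eta_t)|\le\Lip(F)\max|\bar g_t|$. Since $\E\max|\bar g_t|\le N^{d/p}X(t)$, the claim follows from \eqref{repr}.
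\end{proof}

To prove Proposition \ref{prop:energy}, put $X_*=\sup_{t\le R^2}X(t)/\en(t)$, which is finite. We first bound the local averages of $g$, and then bound $g$ by its local averages.

\subsection{Rare regions}
Every event is local and multiplies the local maximum of $|g|$ by at most a constant. Gronwall's lemma therefore gives
\begin{equation}\label{growth}
\E\big[|g_t(x)|^{2p}\,\big|\,\cF_{t-\tau}\big]\le e^{C(1+\tau)}\sum_ye^{-4|x-y|}|g_{t-\tau}(y)|^{2p}.
\end{equation}
Recall that $t_*=(\log R)^{0.99}$. By \eqref{growth}, $X(t)\le R^{\kappa/4}\mathsf B$ for $t\le t_*+2T$.

Suppose that events $E(x)$ satisfy $\PP(E(x)\mid\cF_{t-\tau})\le\exp(-\tau^{1.05})$. The conditional Cauchy--Schwarz inequality, \eqref{growth} and $\en(t-\tau)\le(1+\tau)\en(t)$ give
\begin{equation}\label{rare}
\nn{\mathbf 1_E\,\bar g_t}\lesssim\exp(-\tau^{1.05}/3p)\,X_*\en(t).
\end{equation}
This is where we need the exponent in $(\mathrm C_L)$ to exceed $2$.

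For a local function $U$, put $\sD U_t(x)=\tau_xU(\eta_t+\bar g_t)-\tau_xU(\eta_t)$. Let $r_0\le r\le R^{0.4}$, so that $\lambda_R^+\ll\lambda_r^-$. Let $U$ be supported in $B_{M_r}$, with $\|U\|\lesssim r^3$. We say that $U$ has \emph{size $\varrho\ge r^{-10}$ at scale $r$} if
\[
|U(\eta+g)-U(\eta)|\lesssim\varrho\max_{B_{M_r}}|g|
\]
whenever $|g|\le\lambda_r^-$ and, up to a change at two sites, $\eta$ is both $r$-flat and $r^{1/(1+c)}$-flat about $\alpha$ on $B_{M_r}$. For arbitrary $\eta$, the same bound holds trivially with $r^C$ in place of $\varrho$.

Let $u\ge\max(t_*,r)$. By Corollary \ref{cor:flat}(b), $|\rho_u-\alpha|\le r^{-s}/4$ when $\zeta>0$. So the failure of flatness at time $u$ is covered by the events of Lemma \ref{lem:chain}, taken at polynomially many points and scales. Applying \eqref{rare} to each of them, we get
\begin{equation}\label{size}
\nn{\sD U_u}\lesssim\varrho\,r^\kappa X_*\en(u).
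\end{equation}
The factor $r^\kappa$ accounts for the maximum over $B_{M_r}$.

\subsection{Local averages}
Let $\Theta_*=\Theta_{(2R)^\theta}$. From now on, $q_u$ is the Gaussian kernel of the matrix $I+\operatorname{sym}\Theta_*'(\alpha)$.

\begin{Lemma}\label{lem:coarse}
For $t_*\le t\le R^2$, we have $\nn{q_{\ell_0^2}*\bar g_t}\lesssim\big(R^{\kappa/2}\mathsf B+\ell_0^{-\theta s}X_*\big)\en(t)$.
\end{Lemma}

\begin{proof}
Put $\phi_u(y)=q_{t-u+\ell_0^2}(x-y)$. The norm $\nn\cdot$ is taken in the variable $x$. We use \eqref{mart} on the event $t<\zeta$, with all martingales stopped at $\zeta$. Convolutions are estimated by Minkowski's inequality, and the weight $\omega$ costs only a constant.

We use the following consequence of the Burkholder and Rosenthal inequalities. Suppose that an event at site $y$ and time $u$ changes a martingale by at most a predictable quantity $\xi_u(y)$. Then the increment of the martingale over an interval $I$ has $L^p$ norm at most
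\begin{equation}\label{bdg}
C\Big(\sum_y\sum_{j\in\Z}\ \sup_{u\in I\cap[j,j+1]}\|\xi_u(y)\|_{L^p}^2\Big)^{1/2}.
\end{equation}

\emph{Step 1: early times.} Let $t_1=\max(t_*,t^{1/4})$. If $t\le t_*^4$, then $\nn{\ip{\bar g_{t_1},\phi_{t_1}}}\lesssim R^{\kappa/4}\mathsf B\lesssim R^{\kappa/2}\mathsf B\,\en(t)$.

Otherwise apply \eqref{mart} to $\ip{\eta,\phi_u}$ on $[0,t_1]$. The drift contributes $O(t_1t^{-1/2}X_*)$ and the martingale contributes $O(t_1^{1/2}t^{-d/4}X_*)$. Both are $O(t^{-1/20}X_*\en(t))$. The variables $g_0(y)$ are independent, so the initial value has norm $O(\mathsf B\,\en(t)+\mathsf Bt^{-d/4})$.

\emph{Step 2: the corrected observable.} Cut $[t_1,t]$ into the intervals $I_L$ on which $L^2\le t-u+\ell_0^2\le4L^2$, where $L=\ell_0,2\ell_0,\dots$. Fix one of them. Put $n=n(L)$, $w=L^\theta$, $\ell=w^6$ and $\bar r=w^{15}$. Define
\[
W=H_{[w]}^\ell(0)-\Theta_w(\eta^\ell(0)),\qquad\Phi'=\int_0^{\bar r^2}P_u^{M_{\bar r}}W\,du,\qquad G'=W+\cL\Phi',
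\]
and $V=\Theta_w(\eta^\ell(0))-\Theta_*'(\alpha)\eta^\ell(0)$. On $I_L$ we use the observable
\[
Y=\ip{\eta,\phi}+\ip{\Phi_n,\nabla\phi}+\ip{\Phi',\nabla^2\phi}.
\]
By \eqref{dyn} and the equation satisfied by $\phi$,
\begin{equation}\label{drift}
(\partial_u+\cL)Y=\ip{G_n,\nabla\phi}+\ip{G'+V+H_n-H_{[w]},\nabla^2\phi}+\cdots .
\end{equation}
The dots contain $\ip{\Phi_n,\partial_u\nabla\phi}$ and $\ip{\Phi',\partial_u\nabla^2\phi}$. They also contain pairings of $\eta(0)$, $j_i$ and the $h_m$ with third derivatives of $\phi$, multiplied by $O(\ell)$.

Assertion (S)(i) at smaller scales, Lemma \ref{lem:interp}, \eqref{corr} and Lemma \ref{lem:one} give the following sizes, where $r=r_{m+1}$:
\[
\begin{array}{c|ccccc}
\text{function}&G_n&f_m&\cL f_m&\Phi'&G'\\\hline
\text{scale}&r_n&r&r&\bar r&\bar r\\
\text{size}&r_n^{-a+2s}&r^{2-a+5c}&r^{-a+5c}&\bar r^3&\bar r^{-s}
\end{array}
\]
The function $V$ also has size $\bar r^{-s}$ at scale $\bar r$. Indeed, its first-order term is controlled by $|\eta^\ell(0)-\alpha|+w^{-\delta}$, by Lemma \ref{lem:theta}, and its higher-order terms by $w^{3s}\lambda_R^+$. All these scales are $O(t^{0.18})$, so \eqref{size} applies for $u\ge t_1$. For $h_m$ we use \eqref{hm}, which needs no flatness.

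Two degenerate cases need no flatness either. If $n=0$, then $G_0=J=O(r_0^{-a})$. If $w<r_1$, then $W=0$ and $V$ is linear, with a coefficient $O(w^{-\delta})$.

In every case, applying $\sD$ to \eqref{drift} gives a quantity of norm $O(L^{-2-\theta s}X_*\en(u))$. Since $\int_{I_L}\en(u)du\lesssim L^2\en(t)$, the drift contributes $O(L^{-\theta s}X_*\en(t))$. Let $\bar X=X_*\sup_{I_L}\en$. The values of the two correctors at the ends of $I_L$ contribute $O(L^{-1}\bar X)$.

\emph{Step 3: the martingales.} By \eqref{bdg}, the martingale coming from $\ip{\eta,\phi}$ has norm $O(L^{1-d/2}\bar X)$. The one coming from $\Phi'$ has norm $O(w^{C(d)}L^{-1-d/2}\bar X)$.

For $f_m$ we need a finer bound. Let $\mathsf M^y$ be the stopped martingale of $\tau_yf_m(\eta+g)-\tau_yf_m(\eta)$. Consider a subinterval of $I_L$ of length at most $r^2$. By \eqref{mart} and the sizes of $f_m$ and $\cL f_m$, the increment of $\mathsf M^y$ over it has norm $O(r^{2-a+O(c)}\bar X)$. Here the value at time $\zeta$ is handled by summing $p$-th powers over the events near $y$, which costs a factor $r^{C(d)/p}$. By Burkholder's inequality, the square root of the quadratic variation over the subinterval obeys the same bound.

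One event affects $O(r^{2d+c})$ of the $\mathsf M^y$. Hence the quadratic variation of $\sum_y\int\nabla\phi(y)\cdot d\mathsf M^y$ is at most $Cr^{2d+c}\sum_y\int|\nabla\phi(y)|^2d[\mathsf M^y]$. There are $O(L^2/r^2)$ subintervals, so the squared norm of this martingale is at most
\[
Cr^{2d+c}\cdot L^{-d-2}\cdot\frac{L^2}{r^2}\cdot r^{4-2a+O(c)}\bar X^2\lesssim L^{-2}\bar X^2 .
\]
There are $O(\log L)$ values of $m$.

Since $d\ge3$, the martingales and the end values contribute $O(L^{-1/2}\bar X)$ in total. Moreover $\bar X\lesssim L^{2/5}X_*\en(t)$. Indeed, either $L^2\le t/8$ and $\en(u)\lesssim\en(t)$ on $I_L$, or $\en(t)\gtrsim L^{-2/5}$. Summing over $L\ge\ell_0$ proves the lemma.
\end{proof}

\subsection{Dissipation}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Consider a period $[t_0,t_0+T)\subset[t_*,R^2]$, with $t_0\in T\Z$. We work on the event that the stopping has not occurred before $t_0$, and let $g$ evolve without stopping during the period. Put $\bar X=X_*\en(t_0)$. After the recolouring, $\nn{g_{t_0}}\lesssim\bar X$.

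\emph{Step 1: oscillations.} Use on $\mathcal A$ the equivalent $\ell^p$ norm of the coefficients, and consider the energy $\sum_x\omega(x)\E|g_t(x)|^p$. The variation of $\omega$ and the events (E2) increase it at a relative rate $O(\epsilon+1/R)\le C/T$. By Clarkson's inequality, each averaging on a bond $\{x,y\}$ decreases it by a constant times $\omega(x)|g(x)-g(y)|^p$. Write $x\sim y$ if $x$ and $y$ are holes of the same colour. We obtain
\begin{equation}\label{diss}
\int_{t_0}^{t_0+T}\sum_{\{x,y\}\text{ bond}}\omega(x)\,\E\big[|g_t(x)-g_t(y)|^p;\,x\sim y\big]dt\lesssim\bar X^p .
\end{equation}
The same computation, restarted at time $t$ on the event $t<\zeta$, gives $X(t')\lesssim X(t)$ for $t\le t'$ in one period. The constants do not depend on $T$.

Let $x\sim y$ at an integer time $t$, with $|x-y|\le\ell_0^2$, and join $x$ to $y$ by a shortest path. With a conditional probability bounded below in terms of $\ell_0$, the events affecting the path during $[t,t+1)$ are exactly one event (E1) on each of its bonds, in order, all with heads. The value $g_t(x)$ is then carried along the path and is finally averaged with $g_t(y)$. On the way it changes only at averagings. So $|g_t(x)-g_t(y)|$ is at most the sum of the differences at these averagings. By \eqref{diss}, there is an integer time $t$ in the period at which
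\begin{equation}\label{osc}
\nn{\mathrm{osc}_t}\le C(\ell_0)T^{-1/p}\bar X,\qquad\mathrm{osc}_t(x):=\max_{y\sim x,\ |y-x|\le\ell_0^2}|g_t(x)-g_t(y)| .
\end{equation}

\emph{Step 2: every colour is present.} Put $q=q_{\ell_0^2}$, and let $o(1)$ refer to $\ell_0\to\infty$, uniformly in $T$. Let $E(x)$ be the event that $q*(1-\eta_t)(x)<\frac13$. Since $\alpha\le\frac12$, it is covered by the events of Lemma \ref{lem:chain} with $\ell=\sqrt{\ell_0}$, taken at the points of $B(x,\ell_0^2)$. By \eqref{rare}, $\nn{\mathbf 1_E\,\bar g_t}=o(1)\bar X$.

Let $E'(x)$ be the event that $E(x)$ fails but the holes of some colour have total $q(x-\cdot)$-weight less than $1/(4K)$. Given the clocks, the coins and the trajectory of $\eta$, the colours at time $t$ are independent and uniform. So $E'(x)$ has conditional probability $o(1)$. We need this bound with the weight $|g_t(x)|^p$.

To that end, let $\widetilde w$ start from $K^p|g_{t_0-}|^p$. Exchange its values at every event (E1) with heads. At every event (E2), replace each of its values in $W_b$ by $C$ times their sum. The process $\widetilde w$ does not depend on the colours drawn in this period, and $\sum_x\omega(x)\E\widetilde w_t(x)\lesssim\bar X^p$. The ignored coins affect neither $\eta$, nor the colours, nor $g$. By convexity, $|g_t|^p$ is at most the mean of $\widetilde w_t$ over those coins. Hence
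\[
\nn{\mathbf 1_{E'}\,g_t}^p\le\sum_x\omega(x)\E[\widetilde w_t(x);E'(x)]=o(1)\bar X^p .
\]

\emph{Step 3: conclusion.} Let $x$ be a hole of colour $i$, and suppose that neither $E(x)$ nor $E'(x)$ occurs. The $\mathcal A_i$ component of $q*g_t(x)$ is $\sum_{y\sim x}q(x-y)g_t(y)$, and the weights in this sum add up to at least $1/(4K)$. Therefore
\[
|g_t(x)|\lesssim|q*g_t(x)|+\mathrm{osc}_t(x)+\sum_{|y-x|>\ell_0^2}q(x-y)|g_t(y)| .
\]
The last sum has norm $o(1)\bar X$. Combine this with Step 2, \eqref{osc} and Lemma \ref{lem:coarse} to bound $X(t)$. Up to a constant, the bound propagates to the end of the period and through the following one. All times after $t_*+2T$ are covered in this way, and the earlier ones are covered by \eqref{growth}. Since $\en(t_0)\lesssim\en(t_0+2T)$, we find
\[
X_*\le CR^{\kappa/2}\mathsf B+\big(o(1)+C(\ell_0)T^{-1/p}\big)X_* .
\]
Choose $\ell_0$ and then $T$ so that the bracket is at most $\frac12$. For $R\ge R_*$ we obtain $X_*\le R^\kappa\mathsf B$.
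\end{proof}

\appendix

\section{Auxiliary results}

\begin{Lemma}[Finite speed of propagation]\label{lem:speed}
Let $F$ be supported in $B_{10r}$ and let $t\le r^2$. On any torus,
\[
\|\partial_yP_tF\|\lesssim e^{Cr^2-|y|}\|F\| .
\]
Consequently, for large $r$, one makes an error $O(e^{-r^2}\|F\|)$ by replacing $P_t^{M_r}F$ with $P^N_tF$, $N\ge M_r$, or by applying to $P_t^{M_r}F$ the generator of $\T_{M_r}$ instead of that of $\Z^d$.
\end{Lemma}

\begin{proof}
The first bound is the standard influence estimate for bounded finite-range rates, see \cite[Section I.3]{Li}. The generators differ only near the boundary of the cube, and $M_r\ge r^{2+\kappa}$. Duhamel's formula gives the rest.
\end{proof}

\begin{Lemma}[Interpolation]\label{lem:interp}
Suppose that $|\mathrm d^KU(\rho+\xi\phi)[\phi,\dots,\phi]|\le r^{sK+10}$ for all $0\le\phi\le1-\rho$ and $0\le\xi\le\lambda_r^-$. Then, for $k\le K$ and $|\phi_i|\le1-\rho$,
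\[
|\mathrm d^kU(\rho)[\phi_1,\dots,\phi_k]|\lesssim(\lambda_r^-)^{-k}\big(\|U\|+r^{-10}\big).
\]
If $\rho=\eta$ is a configuration and $g$ is a field on $\eta$ with $|g|\le\lambda_r^-$, then
\[
|U(\eta+g)-U(\eta)|\lesssim(\|U\|+r^{-10})\max|g|/\lambda_r^- .
\]
\end{Lemma}

\begin{proof}
The function $\xi\mapsto U(\rho+\xi\lambda_r^-\phi)$ on $[0,1]$ is bounded by $\|U\|$. Its $K$-th derivative is at most $r^{10-Ksc/2}\le r^{-10}$. The Landau--Kolmogorov inequality bounds its intermediate derivatives by $C(\|U\|+r^{-10})$. Split each $\phi_i$ into positive and negative parts and polarize. The last statement is Taylor's formula, which terminates because $\mathfrak m^{K+1}=0$.
\end{proof}

\section{PDE results}\label{app:pde}

Let $D=I+\operatorname{sym}\Theta'$, where $\|\Theta\|_{C^5}$ is small in terms of $d$. We use the following classical facts \cite{LSU}. For measurable $\rho_0:\R^d\to[0,1]$, equation \eqref{pde} has a solution with values between the infimum and the supremum of $\rho_0$. By the interior De Giorgi--Nash and Schauder estimates, it satisfies
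\begin{equation}\label{reg}
|\partial_t^i\nabla^k\rho_t|\lesssim t^{-i-k/2},\qquad2i+k\le3 .
\end{equation}
Every solution satisfies $\rho=e^{t\Delta}\rho_0+\mathcal T\Theta(\rho)$, where
\[
(\mathcal Tf)_t=\int_0^t\sum_{i,l}\partial_i\partial_l\,e^{(t-u)\Delta}f_{il}(u)\,du .
\]
Put $\|f\|_{L,x}^2=L^{-d-2}\int_0^{L^2}\!\int|f_t(y)|^2e^{-|y-x|/L}\,dy\,dt$.

\begin{Lemma}[Stability]\label{lem:stab}
We have $\|\mathcal Tf\|_{L,x}\lesssim\|f\|_{L,x}$. If $\rho$ is a solution, and $v=e^{t\Delta}v_0+\mathcal T\Theta(v)+Z$ takes values in $[0,1]$, then
\[
\|v-\rho\|_{L,x}\lesssim\|e^{t\Delta}(v_0-\rho_0)\|_{L,x}+\|Z\|_{L,x}.
\]
If $v_0=\rho_0^\ell$ with $\ell\le L$, the first term on the right is $O((\ell/L)^{1/2})$.
\end{Lemma}

\begin{proof}
By scaling, take $L=1$. The symbol of $\mathcal T$ is bounded, so $\mathcal T$ is bounded on unweighted $L^2$. Cut space into unit cubes. The weight is comparable to a constant on neighbouring cubes, and between distant cubes the kernel has Gaussian decay. This proves the first claim. For the second, subtract the two Duhamel formulas and absorb $\mathcal T(\Theta(v)-\Theta(\rho))$ in the left-hand side. The last claim follows from $|e^{t\Delta}(\rho_0^\ell-\rho_0)|\lesssim\min(1,\ell/\sqrt t)$.
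\end{proof}

In particular, solutions are unique. Together with \eqref{reg}, the lemma shows that weak convergence of the initial data implies locally uniform convergence of the solutions at positive times.

\begin{Lemma}[Local maximum principle]\label{lem:max}
Let $\ell\le\sqrt t$ and $\alpha\in[0,1]$. If $|\rho_0^\ell-\alpha|\le\varrho$ on $B(x,M\sqrt t)$, then
\[
|\rho_t(x)-\alpha|\le\varrho+C\big(\ell/\sqrt t+e^{-M/4}\big)^{1/(d+4)} .
\]
\end{Lemma}

\begin{proof}
Let $\rho'$ be the solution whose initial value is $\rho_0^\ell$ in the ball and $\alpha$ outside it. Then $|\rho'-\alpha|\le\varrho$. By Lemma \ref{lem:stab}, $\|\rho-\rho'\|^2_{\sqrt t,x}\lesssim\ell/\sqrt t+e^{-M/4}$. By \eqref{reg}, the left-hand side is at least a constant times $|\rho_t(x)-\rho'_t(x)|^{d+4}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AYZ} N. Alon, R. Yuster, U. Zwick, \emph{Color-coding}, J. ACM 42 (1995).
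\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. 34 (2006).
\bibitem{BK1} J. Bricmont, A. Kupiainen, \emph{Random walks in asymmetric random environments}, Comm. Math. Phys. 142 (1991).
\bibitem{BK2} J. Bricmont, A. Kupiainen, \emph{Diffusion in energy conserving coupled maps}, arXiv:1102.3831.
\bibitem{ELS} G. Eyink, J. Lebowitz, H. Spohn, \emph{Hydrodynamics and fluctuations outside of local equilibrium: driven diffusive systems}, J. Stat. Phys. 83 (1996).
\bibitem{FGW} T. Funaki, C. Gu, H. Wang, \emph{Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process}, arXiv:2404.12234.
\bibitem{FUY} T. Funaki, K. Uchiyama, H.-T. Yau, \emph{Hydrodynamic limit for lattice gas reversible under Bernoulli measures}, in Nonlinear Stochastic PDEs, Springer, 1996.
\bibitem{GLMS} P. Garrido, J. Lebowitz, C. Maes, H. Spohn, \emph{Long-range correlations for conservative dynamics}, Phys. Rev. A 42 (1990).
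\bibitem{GNS} P. Gon\c calves, G. Nahum, M. Simon, \emph{From exclusion to slow and fast diffusion}, arXiv:2301.06585.
\bibitem{GPV} M. Guo, G. Papanicolaou, S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. 118 (1988).
\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
\bibitem{LSU} O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{Li} T. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{N1} G. Nahum, \emph{Continuously parametrised porous media model and scaling limits of kinetically constrained models}, arXiv:2504.12524.
\bibitem{N2} G. Nahum, \emph{Hydrodynamic limit with a Weierstrass-type result}, arXiv:2601.10568.
\bibitem{Q} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. 45 (1992).
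\bibitem{SZ} A.-S. Sznitman, O. Zeitouni, \emph{An invariance principle for isotropic diffusions in random environment}, Invent. Math. 164 (2006).
\bibitem{V} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in Asymptotic Problems in Probability Theory, Longman, 1993.
\bibitem{VY} S. R. S. Varadhan, H.-T. Yau, \emph{Diffusive limit of lattice gas with mixing conditions}, Asian J. Math. 1 (1997).
\bibitem{Y} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991).
\end{thebibliography}

\end{document}
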